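# DISTORTED ROTATIONS IN GROUPS OF ANALYTIC DIFFEOMORPHISMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We adapt the iterated foldings used by Pérez-Marco and Biswas to construct hedgehogs, and show that every irrational rotation is a distortion element in the group of real-analytic diffeomorphisms of the circle. The same holds for rotations of infinite order of every sphere of dimension at least three, and for circle actions without fixed points. We also construct non-linearisable distortion elements.*

## 1. Introduction.

An element $A$ of infinite order in a group is a *distortion element* if it lies in a finitely generated subgroup whose word length satisfies $|A^N|/N\to0$. By subadditivity it is enough to check this along a subsequence. We study this property in the group $\mathrm{Diff}^\omega(M)$ of real-analytic diffeomorphisms of a compact analytic manifold $M$, and first of all for the circle ${\bf T}={\bf R}/{\bf Z}$.

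Franks and Handel [8] asked whether irrational rotations are distorted in groups of diffeomorphisms. Calegari and Freedman [6] proved this in class $C^\infty$ on $S^2$ and in class $C^1$ on the circle. The smooth case was then settled by Avila for the circle and by Militon in general:

**Theorem (Avila [3], Militon [10]).** *A $C^\infty$ diffeomorphism of infinite order of a compact manifold, isotopic to the identity and having a sequence of iterates tending to the identity in the $C^\infty$ topology, is a distortion element.*

See [4] for a constructive proof for circle rotations, and [12] for open questions on distortion in dimension one. The proofs in [3], [6] and [10] store infinitely many maps in finitely many generators by giving them disjoint supports, which is impossible for analytic maps. To our knowledge it was not known whether any irrational rotation is distorted in $\mathrm{Diff}^\omega({\bf T})$. We prove the following:

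**Main Theorem.** *Let $C\subset\mathrm{Diff}^\omega(M)$ be one of the following groups:*

*(a) the group of an analytic circle action on $M$ with no point fixed by the whole circle, for example the rotations of ${\bf T}$;*

*(b) the group $SO(d+1)$ acting on $M=S^d$, where $d\ge3$.*

*Then there are an integer $K$ and words $W_1,W_2,\dots$ in $K$ letters such that, for every sequence $(B_n)$ in $C$, there exist $f_1,\dots,f_K\in\mathrm{Diff}^\omega(M)$ with*
$$W_n(f_1,\dots,f_K)=B_n\qquad\text{for all }n.$$
*For $M={\bf T}$ one can take $K=25$ and all the $f_i$ orientation preserving.*

The words do not depend on the sequence $(B_n)$. This has the following consequences.

**Corollary 1.** *Every element $A\in C$ of infinite order is a distortion element of $\mathrm{Diff}^\omega(M)$. Moreover, given any $\chi:{\bf N}\to{\bf N}$, the finitely generated subgroup can be chosen so that, for infinitely many $L$, some $N\ge\chi(L)$ satisfies $|A^N|\le L$.*

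**Corollary 2.** *Every analytic circle diffeomorphism with Diophantine rotation number is a distortion element of $\mathrm{Diff}^\omega({\bf T})$.*

**Corollary 3.** *Every countable subgroup of $PSL(2,{\bf R})$ lies in a finitely generated subgroup of $\mathrm{Diff}^\omega({\bf T})$. In particular there is such a subgroup containing ${\bf Q}/{\bf Z}$; it is neither residually finite nor virtually torsion-free.*

Distortion is not confined to linearisable maps:

**Complement.** *There is a distortion element of $\mathrm{Diff}^\omega({\bf T})$ which has irrational rotation number and is not $C^1$-conjugate to a rotation.*

Our substitute for disjoint supports comes from the constructions of Pérez-Marco [13] and Biswas [5], whose scheme is related to that of Anosov and Katok [1]. They compose infinitely many foldings with finer and finer translation symmetries, choosing the parameters so that a fixed complex domain survives. A rational translation then feels only finitely many of the foldings. They use this to shape an invariant set. We use it to recover each factor of an infinite composition *exactly*, by a finite word.

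Section 2 describes the construction, and section 3 proves the main theorem and its corollaries. The complement is proved in section 4.

## 2. The construction.

### 2.1 General idea of the construction.

Each generator will be an infinite composition $k_1k_2k_3\cdots$. The factor $k_n$ commutes with the rotation by $2^{-n}$, and the rotation by $2^{-n-1}$ conjugates it to its inverse.

Suppose that the latter rotation and $k_1,\dots,k_{n-1}$ are already words in the generators. We remove these factors and take one commutator with the rotation. All later factors cancel, and exactly $k_n^2$ remains.

To continue, the squares obtained from the various generators must yield three things: the prescribed rotation, the next dyadic rotation, and the maps $k_n$ themselves. We arrange this by taking $k_n$ to be a finite cover of a Möbius map on each orbit of the circle action.

### 2.2 Two identities for Möbius maps.

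Let $G$ be the group of lifts to ${\bf R}$, under $s\mapsto e^{2\pi is}$, of the automorphisms of the unit disk acting on the unit circle. It is the universal cover of $SU(1,1)$. The translation $T_\alpha(s)=s+\alpha$ lies over $\mathrm{diag}(e^{\pi i\alpha},e^{-\pi i\alpha})$.

For $u\in{\bf C}$, let $e(u)$ be the exponential in $G$ of the matrix $\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix}$. Explicitly,
$$e(u)(s)=s+\frac1{2\pi i}\log\frac{1+ce^{-2\pi is}}{1+\bar ce^{2\pi is}},\qquad c=u\,\frac{\tanh|u|}{|u|}.\tag{1}$$
We have $e(u/2)^2=e(u)$, $\ e(-u)=e(u)^{-1}$ and $T_\alpha e(u)T_{-\alpha}=e(e^{2\pi i\alpha}u)$.

**Lemma 2.2.1.** *There exist $\eta>0$, functions $a,b$ holomorphic near $\{|y|\le\eta\}$, and functions $\psi_1,\dots,\psi_4$ holomorphic near $\{|y|,|\sigma|\le\eta\}$, with the following properties. They are real at real points, $a(0),b(0)\in(0,1)$, and $|\psi_l|\le1$. For $y=|u|^2\le\eta$ and real $\sigma$ with $|\sigma|\le\eta$,*

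*(i) $\ e(u/2)=T_{-b(y)}\,e(u)\,T_{a(y)}\,e(u)\,T_{-b(y)}$;*

*(ii) $\ e(u_1)e(u_2)e(u_3)^{-1}e(u_4)^{-1}=T_{y\sigma}$, where $u_l=e^{2\pi i\psi_l(y,\sigma)}u$.*

**Proof:** Write $u=\lambda\zeta$ with $\lambda\ge0$ and $|\zeta|=1$. For $|\alpha|<1/2$ we claim that
$$e(u)T_\alpha e(u)=T_\beta\,e(\lambda'\zeta)\,T_\beta,\tag{2}$$
where $|\beta|<1/4$ and
$$\sinh\lambda'=\sinh2\lambda\,\cos\pi\alpha,\qquad\tan2\pi\beta=\frac{\tan\pi\alpha}{\cosh2\lambda}.$$
In $SU(1,1)$ the first row of the left side of (2) is
$$(\cosh2\lambda\cos\pi\alpha+i\sin\pi\alpha,\ \ \zeta\sinh2\lambda\cos\pi\alpha),$$
and that of the right side is $(e^{2\pi i\beta}\cosh\lambda',\ \zeta\sinh\lambda')$. These agree. The two sides agree in $G$ when $\lambda=0$, where $\beta=\alpha/2$, and hence for all $\lambda$ by continuity. Note that $\beta$ is holomorphic in $\alpha$ and $y=\lambda^2$.

For (i), define $\alpha=a(y)$ by $\cos\pi\alpha=\sinh(\lambda/2)/\sinh2\lambda$. The right side is holomorphic in $y$ and equals $1/4$ at $y=0$. Then $\lambda'=\lambda/2$, and we let $b(y)$ be the corresponding value of $\beta$.

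For (ii), note that changing the sign of $\alpha$ changes the sign of $\beta$ and preserves $\lambda'$. Eliminating $e(\lambda'\zeta)$ between the two resulting instances of (2) gives
$$e(u)\,T_\alpha\,e(u)\,T_{-2\beta}\,e(u)^{-1}\,T_\alpha\,e(u)^{-1}=T_{2\beta}.$$
Moving the translations to the right, we see that the product in (ii) equals $T_{4\beta-2\alpha}$ when
$$(\psi_1,\psi_2,\psi_3,\psi_4)=(0,\ \alpha,\ \alpha-2\beta,\ 2\alpha-2\beta).$$
Now $4\beta-2\alpha=y\,H(y,\alpha)$ with $H$ holomorphic, $H(y,0)=0$ and $\partial_\alpha H(0,0)=-4$. The implicit function theorem solves $H(y,\alpha)=\sigma$ for $\alpha$ near $(y,\sigma)=(0,0)$. All the $\psi_l$ vanish at that point, so they are bounded by $1$ for $\eta$ small. $\diamondsuit$

Identity (ii) is the classical fact that transport around a hyperbolic rhombus is a rotation by its area.

### 2.3 Twists and folds.

Let $(R_t)_{t\in\bf R}$ be an analytic flow on $M$, and let $\varphi=(\varphi_1,\dots,\varphi_r):M\to{\bf C}^r$ be analytic, with
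$$|\varphi_i|\le1,\qquad\varphi\circ R_t=e^{2\pi it}\varphi.$$
The functions $x_i=|\varphi_i|^2$ are invariant under the flow. Write $x=(x_1,\dots,x_r)$. On the circle we take $r=1$ and $\varphi(s)=e^{2\pi is}$, so that $x=1$.

For a real analytic function $P$ of $x$, the *twist* $[P]$ is the map $p\mapsto R_{P(x(p))}p$. We have $[P][P']=[P+P']$, and $[t]=R_t$ for a constant $t$.

Fix an integer $q\ge1$. The analytic maps $p\mapsto g_p$ from $M$ to $G$ which satisfy
$$g_{R_tp}=T_{-qt}\,g_p\,T_{qt}$$
form a group under pointwise multiplication. Put $\hat g(p)=R_{g_p(0)/q}\,p$. Then
$$\hat g(R_tp)=R_{g_p(qt)/q}\,p.$$
Hence $g\mapsto\hat g$ is a homomorphism into $\mathrm{Diff}^\omega(M)$, and each $\hat g$ commutes with $R_{1/q}$. The twist $[P]$ is obtained from $g_p=T_{qP(x(p))}$.

Let $\varrho\ge4$. Let $\psi$ be holomorphic on $\{\max|x_i|<\varrho^2\}$, real at real points, and bounded by $1$. The *fold* of order $q$, index $i$, amplitude $\varepsilon>0$ and direction $\psi$ is the map $k=\hat g$ given by
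$$g_p=e(u(p)/2),\qquad u=\varepsilon\,e^{2\pi i\psi(x)}\,\overline{\varphi_i}^{\,q}.$$
This $g$ has the required equivariance, and $|u|^2=\varepsilon^2x_i^q$. Since $T_{1/2}\,e(u/2)\,T_{-1/2}=e(u/2)^{-1}$, we obtain
$$R_{1/q}\,k=k\,R_{1/q},\qquad R_{1/(2q)}\,k\,R_{1/(2q)}^{-1}=k^{-1}.\tag{3}$$

We next complexify. In (1), applied to $u/2$ at $s=0$, replace $\varphi_i,\overline{\varphi_i},x_i$ by $z_i,w_i,z_iw_i$. For small $\varepsilon$ this gives
$$k(p)=R_{v(\varphi(p),\overline{\varphi(p)})}\,p,$$
where $v(z,w)$ is holomorphic on the polydisk of radius $\varrho$ in ${\bf C}^{2r}$. We call $\sup|v|$ the *$\varrho$-size* of $k$. For fixed $q$ and $\varrho$ it tends to $0$ with $\varepsilon$, uniformly in $\psi$.

**Lemma 2.3.1.** *Let $\Omega\subset{\bf C}^D$ be open and convex, and let $\Omega_\rho$ be its $\rho$-neighbourhood for the maximum norm. Suppose $F_n:\Omega_2\to{\bf C}^D$ are holomorphic, $|F_n-\mathrm{id}|\le\delta_n$ and $\sum\delta_n\le1/100$. Then $F_1\circ\dots\circ F_N$ converges uniformly on $\Omega$ to a map $F$ with $|F-\mathrm{id}|\le\sum\delta_n$ and $\|DF-I\|\le1/50$.*

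**Proof:** Cauchy's estimate gives $\|DF_n-I\|\le\delta_n$ on $\Omega_1$. Each finite composition is defined on $\Omega_{1/2}$, with all intermediate images in $\Omega_1$. Its derivative is therefore within $e^{1/100}-1<1/50$ of $I$, so it is $2$-Lipschitz on the convex set $\Omega_{1/2}$. Consequently the compositions of lengths $N$ and $N-1$ differ on $\Omega$ by at most $2\delta_N$. $\diamondsuit$

**Lemma 2.3.2.** *If the folds $k_n$ have $4$-size at most $10^{-4}2^{-n}$, then for each $n\ge1$ the maps $k_nk_{n+1}\cdots k_N$ converge uniformly on $M$ to an analytic diffeomorphism.*

**Proof:** Let $v_n$ be the function associated with $k_n$. Apply Lemma 2.3.1 to
$$F_n(z,w,s)=(e^{2\pi iv_n}z,\ e^{-2\pi iv_n}w,\ s+v_n),$$
where $\Omega$ is the product of the polydisk of radius $2$ with ${\bf C}$. The last coordinate adds up the times of the successive flows. The limit on $M$ is therefore $p\mapsto R_{V(p)}p$, where $V$ is real analytic and $|\frac d{dt}V(R_tp)|\le2\pi/50<1$.

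The equation $t+V(R_tp)=0$ then has a unique solution $t(p)$, which is analytic in $p$. The map $p\mapsto R_{t(p)}p$ is the inverse of the limit. $\diamondsuit$

### 2.4 From twists to rotations.

Folds of order $q$ will produce only twists by functions divisible by some $x_i^q$. To recover the flow itself we use the following property.

**(P)** *There are a finite set $E\subset\mathrm{Diff}^\omega(M)$ and an integer $J$ such that, for every $q\ge1$, there are indices $i_1,\dots,i_J$, real polynomials $P_1,\dots,P_J$ in $x$, and a word $V_q$ with*
$$R_t=V_q\big(E,\,[t\,x_{i_1}^qP_1],\dots,[t\,x_{i_J}^qP_J]\big)\qquad\text{for all }t\in{\bf R}.$$

**Proposition 2.4.1.** *A circle action without fixed points admits, after a linear change of time, a map $\varphi$ satisfying* (P) *with $E=\emptyset$ and $J=r$.*

**Proof:** Let the action have period $1$. Analytic functions separate the points of $M$, since $M$ embeds analytically in Euclidean space [11]. So for each $p$ there is a real analytic function $h$ which is not constant on the orbit of $p$. One of its Fourier components
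$$h_\nu=\int_0^1e^{-2\pi i\nu t}\,h\circ R_t\,dt,\qquad\nu\ge1,$$
is non-zero at $p$. It is analytic and satisfies $h_\nu\circ R_t=e^{2\pi i\nu t}h_\nu$.

By compactness, finitely many such functions have no common zero. Take powers of them so that they have the same weight $\nu$, and divide by the square root of the sum of their squared moduli. After rescaling time by $\nu$, we obtain $\varphi$ with $\sum x_i=1$.

Every monomial of $(\sum x_i)^{rq}$ is divisible by some $x_i^q$. Thus $1=\sum x_i^qP_i$ on $M$, and $R_t=\prod_i[t\,x_i^qP_i]$. $\diamondsuit$

**Proposition 2.4.2.** *Let $d\ge3$. Write points of $S^d$ as $(z_1,z_2,\omega)\in{\bf C}^2\times{\bf R}^{d-3}$, let $R_t$ multiply $z_1$ and $z_2$ by $e^{2\pi it}$, and let $\varphi=(z_1,z_2)$. Then* (P) *holds with $J=2$.*

**Proof:** For a real polynomial function $P$ invariant under rotation of $z_1$, put
$$\langle P\rangle(z_1,z_2,\omega)=(e^{2\pi iP}z_1,z_2,\omega).$$
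These maps satisfy $\langle P\rangle\langle P'\rangle=\langle P+P'\rangle$. Let $\kappa$ be complex conjugation of $z_2$, and let $\tau$ exchange $z_1$ and $z_2$. For $P=P(x_1,x_2)$ we have
$$[P]\,\kappa\,[P]\,\kappa=\langle2P\rangle,\qquad R_t=\langle t\rangle\,\tau\,\langle t\rangle\,\tau.\tag{4}$$
If $g\in SO(d-1)$ acts on $\xi=(z_2,\omega)$, then $g^{-1}\langle P\rangle g=\langle P\circ g\rangle$.

Let $\Lambda\subset SO(d-1)$ be generated by the rotations through $\arccos(3/5)$ in the coordinate planes. It is dense, since this angle is not a rational multiple of $\pi$, and it consists of rational matrices. Let $E$ consist of these generators together with $\kappa$ and $\tau$.

The real span of the polynomials $x_2^q\circ g$, $g\in\Lambda$, is finite-dimensional, hence invariant under $SO(d-1)$. It therefore contains the average of $x_2^q$, which is a positive multiple of $|\xi|^{2q}$. All the polynomials $x_2^q\circ g$ and $|\xi|^{2q}$ have rational coefficients. So there are $g_j\in\Lambda$ and integers $n_j$ and $D\ge1$ with
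$$\sum_jn_j\,x_2^q\circ g_j=D|\xi|^{2q}=D(1-x_1)^q.$$
Choose polynomials $X,Y$ in $x_1$ with $Xx_1^q+Y(1-x_1)^q=1$. Then
$$\langle t\rangle=\langle tXx_1^q\rangle\prod_j\big(g_j^{-1}\langle tYx_2^q/D\rangle g_j\big)^{n_j}.$$
With (4), this proves (P) for $P_1=X/2$ and $P_2=Y/(2D)$. $\diamondsuit$

### 2.5 Choice of the parameters at one stage.

Assume (P), and put $m=4(4J+2r)$.

**Proposition 2.5.1.** *Given $q\ge1$, $\varrho\ge4$ and $\delta>0$, there are words $U,U',U_1,\dots,U_m$ with the following property. For all $t,t'\in[0,1]$ there are folds $k_1,\dots,k_m$ of order $q$ and $\varrho$-size at most $\delta$ such that, writing ${\bf k}^2=(k_1^2,\dots,k_m^2)$,*
$$R_t=U(E,{\bf k}^2),\qquad R_{t'}=U'(E,{\bf k}^2),\qquad k_\mu=U_\mu(E,{\bf k}^2)\quad(1\le\mu\le m).$$

**Proof:** Choose $\varepsilon$ so small that $\varepsilon^2\varrho^{2q}\le\eta$ and every fold of order $q$ and amplitude $\varepsilon$ has $\varrho$-size at most $\delta$. Put $y_i=\varepsilon^2x_i^q$. Consider the following list of $4J+2r$ functions:

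- $c\,x_{i_j}^qP_j$, for $1\le j\le J$ and $c=t,\ t',\ a(0)/q,\ b(0)/q$;
- $(a(y_i)-a(0))/q$ and $(b(y_i)-b(0))/q$, for $1\le i\le r$.

Each has the form $x_i^qQ$, where $Q$ is holomorphic on $\{\max|x_j|<\varrho^2\}$, real at real points, and bounded independently of $t,t'$. Choose an integer $N$, independent of $t,t'$, such that $\sigma=qQ/(N\varepsilon^2)$ satisfies $|\sigma|\le\eta$ for every function in the list.

To the function $x_i^qQ$ attach four folds $k_{(1)},\dots,k_{(4)}$ of order $q$, index $i$ and amplitude $\varepsilon$, with directions $\psi_l(y_i,\sigma)$. This gives $m$ folds in all. Lemma 2.2.1(ii), applied pointwise, gives
$$\big(k_{(1)}^2k_{(2)}^2k_{(3)}^{-2}k_{(4)}^{-2}\big)^N=[y_i\sigma/q]^N=[x_i^qQ].$$
So the twist by each function in the list is a word in ${\bf k}^2$. By (P), the maps $R_t$, $R_{t'}$, $R_{a(0)/q}$ and $R_{b(0)/q}$ are words in $E$ and ${\bf k}^2$. The same is then true of $[a(y_i)/q]$ and $[b(y_i)/q]$.

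Finally, by Lemma 2.2.1(i), every fold $k$ of order $q$, index $i$ and amplitude $\varepsilon$ satisfies, whatever its direction,
$$k=[b(y_i)/q]^{-1}\,k^2\,[a(y_i)/q]\,k^2\,[b(y_i)/q]^{-1}.$$
None of the words used depends on $t$ or $t'$. $\diamondsuit$

The last step is what keeps the number of generators bounded: all folds with the same index are recovered from their squares by the same two twists.

## 3. Proof of the main theorem.

We first isolate the algebraic part of the argument.

**Lemma 3.1.** *In a group, suppose given a finite set $E$ and elements $A_n$, $B_n$, $k_{n,\mu}$, $f_\mu$, where $n\ge1$ and $\mu$ runs over a finite set. Assume that for all $n$ and $\mu$:*

*(1) $(k_{1,\mu}\cdots k_{n,\mu})^{-1}f_\mu$ commutes with $A_n$;*

*(2) $A_nk_{n,\mu}A_n^{-1}=k_{n,\mu}^{-1}$;*

*(3) $A_{n+1}$, $B_n$ and each $k_{n,\mu}$ are given words in $E$ and the squares $(k_{n,\mu'}^2)_{\mu'}$.*

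*Then $B_n$ is a word in $E$, $A_1$ and the $f_\mu$. This word depends only on the words in (3) at the stages $1,\dots,n$.*

**Proof:** Suppose inductively that $A_n$ and all the $k_{j,\mu}$ with $j<n$ have been expressed in this way. Then so has
$$g=(k_{1,\mu}\cdots k_{n-1,\mu})^{-1}f_\mu.$$
By (1), $g$ is the product of $k_{n,\mu}$ with an element commuting with $A_n$. Using (2),
$$gA_ng^{-1}A_n^{-1}=k_{n,\mu}A_nk_{n,\mu}^{-1}A_n^{-1}=k_{n,\mu}^2.$$
Now (3) expresses $B_n$, $A_{n+1}$ and the $k_{n,\mu}$, and the induction continues. $\diamondsuit$

**Proposition 3.2.** *Assume* (P). *There are words $W_n$ in $m+1+|E|$ letters such that, for every sequence $(t_n)$ in $[0,1]$, some tuple of elements of $\mathrm{Diff}^\omega(M)$ gives $W_n$ the value $R_{t_n}$ for all $n$.*

**Proof:** At stage $n$ apply Proposition 2.5.1 with
$$q=2^n,\qquad\varrho=4,\qquad\delta=10^{-4}2^{-n},\qquad t=t_n,\qquad t'=2^{-n-2}.$$
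Call the resulting folds $k_{n,\mu}$. By Lemma 2.3.2,
$$f_\mu=\lim_{N\to\infty}k_{1,\mu}k_{2,\mu}\cdots k_{N,\mu}$$
is an analytic diffeomorphism, and so is each tail of this product.

Put $A_n=R_{2^{-n-1}}$ and $B_n=R_{t_n}$. By (3) of section 2.3, every fold of a stage later than $n$ commutes with $A_n$, and so the tail does too. The same formula shows that $A_n$ conjugates $k_{n,\mu}$ to its inverse. Proposition 2.5.1 supplies the third hypothesis of Lemma 3.1, with words independent of $(t_n)$. That lemma completes the proof. $\diamondsuit$

**Proof of the main theorem:** In case (a), use Proposition 2.4.1. The rescaled flow has an integer period $\nu$, so each element of $C$ is $R_t^\nu$ for some $t\in[0,1]$, and Proposition 3.2 applies. For the circle, $r=J=1$ and $E=\emptyset$, so there are $24+1$ generators. They all preserve orientation.

In case (b), use Proposition 2.4.2. By (4), a rotation of the $z_1$-plane is $R_t\kappa R_t\kappa$ for some $t\in[0,1]$. Every element of $SO(d+1)$ is a product of rotations in a fixed ordered list of $d(d+1)/2$ coordinate planes. Each of these is conjugate to a rotation of the $z_1$-plane by a permutation matrix. Add the permutation matrices to the generators, and use $d(d+1)/2$ consecutive stages of Proposition 3.2 for each $B_n$. $\diamondsuit$

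**Proof of Corollary 1:** Let $L_n\ge n$ bound the length of $W_n$. Take $B_1=A$, and for $n\ge2$ take $B_n=A^{N_n}$ with $N_n\ge\max(\chi(L_n),nL_n)$. Then $|A^{N_n}|\le L_n\le N_n/n$. $\diamondsuit$

**Proof of Corollary 2:** By the theorem of Herman and Yoccoz (see [14]), an analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to the rotation. Distortion is invariant under conjugacy. $\diamondsuit$

**Proof of Corollary 3:** By (2) of section 2.2, each $e(\lambda')$ with $0<\lambda'\le2$ is a word in $e(1)$ and translations. Taking powers and using the Cartan decomposition, every element of $PSL(2,{\bf R})$ is a word in the projection of $e(1)$ and rotations. A countable subgroup involves only countably many rotations, so the main theorem applies.

Since ${\bf Q}/{\bf Z}$ is divisible, it lies in every finite index subgroup of any group containing it. This gives the last assertion. $\diamondsuit$

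## 4. Non-linearisable distortion elements.

We now conjugate stage $n$ by a map $L_n$, where the sequence $(L_n)$ diverges as in [5] and [13]. Following Chéritat's variant [7] of those constructions, we use entire maps without critical points.

We identify circle maps with their lifts, and write $\|g\|_w=\sup_{|\mathrm{Im}\,s|<w}|g(s)-s|$. Call $L$ *admissible* if it is entire, real on ${\bf R}$, commutes with $s\mapsto s+1$, and has no critical point. Admissible maps are closed under composition.

**Lemma 4.1.** *If $L$ is admissible and $w,\delta>0$, there are $w',\delta'>0$ such that $\|g\|_{w'}\le\delta'$ implies $\|L^{-1}gL\|_w\le\delta$.*

**Proof:** By periodicity and compactness, $L$ maps the strip of half-width $w$ into a strip. For the same reason it has local inverses on disks of a uniform radius about the points $L(s)$, with uniformly bounded derivative. Apply these inverses to $g(L(s))$. $\diamondsuit$

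We also use the local conjugacy theorem with a translation parameter.

**Theorem (Arnold [2]; see also the appendix of [9]).** *Let $\gamma$ be the golden mean and let $w,\epsilon>0$. There is $\delta>0$ such that every analytic circle diffeomorphism $F$ with $\|FR_{-\gamma}\|_{2w}\le\delta$ can be written $F=R_\lambda hR_\gamma h^{-1}$, with $\lambda\in{\bf R}$ and $\|h\|_w\le\epsilon$.*

If $g$ commutes with $R_{1/Q}$, we can apply this to $F(s)=Q\,g((s+\gamma)/Q)$. It follows that if $\|g\|_{2w}$ is small enough, depending on $Q$ and $w$, then
$$g=R_\lambda\cdot hR_{\gamma/Q}h^{-1}\cdot R_{\gamma/Q}^{-1},\qquad hR_{1/Q}=R_{1/Q}h,\qquad\|h\|_w\le1/4.\tag{5}$$

### 4.1 Inductive choice of the parameters.

We shall choose admissible maps $L_n$ and powers of two $Q_n$, starting from $L_0=\mathrm{id}$ and $Q_0=2$. Put
$$A_n=L_n^{-1}R_{1/Q_n}L_n.$$
The stages in this section are numbered from $0$. Given $L_n$ and $Q_n$, we make the following choices in order.

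**(a)** By Lemma 4.1, choose $w_n,\delta_n$ such that $\|g\|_{w_n}\le\delta_n$ implies $\|L_n^{-1}gL_n\|_3\le2^{-n}/200$.

Fix the words of Proposition 2.5.1 for $q=Q_n/2$. Here we take $\varrho$ so large and $\delta$ so small that the folds satisfy $\|hkh^{-1}\|_{w_n}\le\delta_n$ whenever $\|h\|_{w_n+2}\le1/4$.

**(b)** Put $w_n'=2(w_n+2)$. Choose $\delta_n'\le1/100$ such that (5) holds, with $Q=Q_n$ and $w=w_n+2$, for every $g$ which commutes with $R_{1/Q_n}$ and satisfies $\|g\|_{w_n'}\le\delta_n'$.

For such a $g$, take two sets of folds from (a): one for $(t,t')=(\lambda\bmod1,\ \gamma/Q_n)$, and one for $t=t'=\gamma/Q_n$. Conjugate the second set by $h$. Since $E=\emptyset$ on the circle, (5) shows that $g$ and these $2m$ maps are words in the squares of the $2m$ maps. These words do not depend on $g$. The $2m$ maps also satisfy both relations in (3) of section 2.3, since $h$ commutes with $R_{1/Q_n}$.

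We shall do this for two maps $g$, to be specified below, and conjugate the resulting $4m$ maps by $L_n$.

**(c)** The words used at stages $0,\dots,n$ are now fixed. Hence so is the word for $B_n$ produced by Lemma 3.1. Choose a positive multiple $N_n$ of $Q_n$ which is at least $n$ times the length of this word, and at least $N_{n-1}$ if $n\ge1$.

**(d)** Let $L_{n+1}=\ell\circ L_n$, where
$$\ell(s)=c\int_0^s\exp(b\cos2\pi Q_n\tau)\,d\tau$$
and the constant $c>0$ is chosen so that $\ell$ commutes with $R_{1/Q_n}$. Take the constant $b$ so large that $\max L_{n+1}'/\min L_{n+1}'>n+1$ on ${\bf R}$.

Then choose $Q_{n+1}\ge2^{n+1}Q_n$ so large that some power of $A_{n+1}$ has derivative greater than $n+1$ at some point, and that
$$\|L_jA_{n+1}^NL_j^{-1}\|_{w_j'+2}\le2^{-n-1}\delta_j'\qquad(0\le j\le n,\ \ 1\le N\le N_n).\tag{6}$$
The first requirement can be met because the supremum, over $t$ and over the circle, of $(L_{n+1}^{-1}R_tL_{n+1})'$ is the ratio above. The second follows from Lemma 4.1, since $L_{n+1}L_j^{-1}$ is admissible.

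### 4.2 Proof of the complement.

For $i\ge n$ we have $A_n=L_i^{-1}R_{1/Q_n}L_i$, so the maps $A_n$ commute. By (6) with $j=0$ and Lemma 2.3.1,
$$f=A_0A_1A_2\cdots$$
is an analytic diffeomorphism. Its rotation number is $\sum1/Q_n$. This is irrational, because its binary expansion is infinite and has unbounded gaps.

The map $F_n=A_0\cdots A_n$ equals $L_n^{-1}R_{p/Q_n}L_n$ with $p$ odd. Its iterates are therefore all the powers of $A_n$. By (d), for $n\ge1$ some $F_n^N$ with $N\le Q_n$ has derivative greater than $n$ at some point. Now
$$f^N=F_n^N\prod_{i>n}A_i^N,$$
and the last product has derivative at least $1/2$, by (6) and Lemma 2.3.1. The derivatives of the iterates of $f$ are thus unbounded, so $f$ is not $C^1$-conjugate to a rotation.

Put $B_n=f^{N_n}=\prod_{i>n}A_i^{N_n}$. The two maps
$$L_nA_{n+1}L_n^{-1}\qquad\text{and}\qquad L_nB_nL_n^{-1}$$
commute with $R_{1/Q_n}$. By (6) and Lemma 2.3.1, they are within $\delta_n'$ of the identity on the strip of half-width $w_n'$. We use them as the two maps $g$ in (b), and call the resulting $4m$ conjugated maps $k_{n,\mu}$.

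By (a) and Lemma 2.3.1, the products $f_\mu=k_{0,\mu}k_{1,\mu}\cdots$ are analytic diffeomorphisms. The map $A_n$ conjugates $k_{n,\mu}$ to its inverse. It commutes with $k_{i,\mu}$ for $i>n$, because $Q_n$ divides $Q_i/2$.

Lemma 3.1 therefore applies. In the group generated by $f$, $A_0$ and the $f_\mu$, choice (c) gives $|f^{N_n}|\le N_n/n$ for $n\ge1$. Hence $f$ is a distortion element. $\diamondsuit$

## 5. Remarks.

1. Every symmetric subadditive function $l:\mathrm{Diff}^\omega(M)\to[0,\infty)$ is bounded on $C$. Otherwise we could choose $B_n$ with $l(B_n)>n|W_n|$, whereas the main theorem gives $l(B_n)\le|W_n|\max_il(f_i)$. This is the argument of Cornulier's appendix to [6].

2. The sphere $S^2$ is not covered. The twists produced at stage $n$ vanish to high order at the two poles, and we do not know how to recover a rotation from them. In higher dimensions Proposition 2.4.2 does this by using the remaining coordinates.

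3. We do not prove that every analytic circle diffeomorphism with irrational rotation number is distorted. The proof in section 4 uses the torsion elements $A_n$ of the centraliser of $f$, which a general diffeomorphism need not have.
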